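\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem*{main}{Main Theorem}

\numberwithin{equation}{section}

\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bA}{\mathbf{A}}

\begin{document}

\title[Regular projections on worm domains]
{Regular projections on worm domains by Gaussian averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A Gaussian average of conjugates of the Bergman projection of the model worm
domain is a projection onto the Bergman space which preserves every Sobolev
space $W^s$, $s\ge0$. This gives a short proof of a theorem of Barrett, Ehsani
and Peloso, without their restriction to a single Fourier mode and without
their vanishing condition at the boundary.
\end{abstract}

\maketitle

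\section*{Introduction}

This paper concerns the model worm domains
\begin{equation*}
D_\beta=\big\{(z_1,z_2)\in\mathbb{C}^2:\
\operatorname{Re}\big(z_1e^{-i\log|z_2|^2}\big)>0,\
\big|\log|z_2|^2\big|<\beta-\pi/2\big\},
\end{equation*}
where $\beta>\pi/2$. Irregularity of the Bergman projection on a bounded,
non-smooth domain of this type was found by Kiselman \cite{Ki91}. Barrett
\cite{Ba92} proved that the Bergman projection of $D_\beta$ is unbounded in
Sobolev norms of high order, and transferred this to the smooth worm domains of
Diederich and Forn\ae ss \cite{DF77}. Christ \cite{Ch96} then showed that
Condition $R$ fails on those domains. The $L^p$ theory on $D_\beta$ is due to
Krantz and Peloso \cite{KP08}; see \cite{MP20} for a survey.

Barrett, Ehsani and Peloso \cite{BEP15} showed that regularity can be recovered
if one gives up orthogonality. To state their result we need some notation. For
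an integer $m\ge0$, the Sobolev space $W^m(D_\beta)$ is defined by the norm
\begin{equation*}
\|f\|_{W^m}^2=\sum_{|\alpha|+|\gamma|\le m}
\|\partial_z^\alpha\partial_{\overline z}^\gamma f\|_{L^2(D_\beta)}^2 .
\end{equation*}
As in \cite{BEP15}, non-integer orders are reached by interpolation: we take
$W^{m+\vartheta}=[W^m,W^{m+1}]_\vartheta$ for $0<\vartheta<1$. The closure of
$C_0^\infty(D_\beta)$ in $W^s(D_\beta)$ is written $W^s_{\mathscr D}(D_\beta)$.

Let $B(D_\beta)$ be the space of square integrable holomorphic functions, and
let $\rho_\theta(z)=(z_1,e^{i\theta}z_2)$. For $j\in\mathbb{Z}$, the functions
in $L^2(D_\beta)$ with $f\circ\rho_\theta=e^{ij\theta}f$ for all $\theta$ form
a subspace $L^2_j(D_\beta)$. Its intersections with $B(D_\beta)$ and
$W^s(D_\beta)$ are written $B_j(D_\beta)$ and $W^s_j(D_\beta)$.

The main theorem of \cite{BEP15} provides, for each $j$, a bounded projection
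of $L^2(D_\beta)$ onto $B_j(D_\beta)$ which maps $W^s_{\mathscr D}(D_\beta)$
to $W^s_j(D_\beta)$ for all $s\ge0$. Its proof, the only earlier one we know,
computes the kernel of $B_{-1}(D_\beta)$ as a Fourier integral and adds an
infinite series to cancel the unwanted poles of the integrand. The estimates
then come from contour shifts, integration by parts and a Hardy inequality.
Two problems are left open in \cite[Section 6]{BEP15}: to remove the subscript
$\mathscr D$, and to treat all $j$ with one operator.

We need no formula for the Bergman kernel. On $D_\beta$ the imaginary powers
$z_1^{i\lambda}$ are bounded holomorphic functions with bounded reciprocals.
Conjugating the Bergman projection $\bP$ by one of them gives another
projection onto $B(D_\beta)$, and we average these:
\begin{equation*}
\bT f=\frac1{\sqrt\pi}\int_{\mathbb{R}}e^{-\lambda^2}\,
z_1^{i\lambda}\,\bP\big(z_1^{-i\lambda}f\big)\,d\lambda .
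\end{equation*}
Conjugating $\bT$ by $z_1^k$ only translates the Gaussian by $ik$, so
$z_1^{-k}\bT z_1^k$ is bounded on $L^2$. Also, $\bT$ commutes with dilations
in $z_1$ and rotations in $z_2$. These two facts give all the Sobolev
estimates.

The devices involved are classical. Gaussian averaging is the usual way to
produce entire elements for a one-parameter group \cite[Section 2.5.3]{BR87}.
Here it amounts to multiplying a reproducing kernel by a holomorphic weight
equal to $1$ on the diagonal, in the spirit of Berndtsson and Andersson
\cite{BA82}. Commuting the Bergman projection with the generators of
symmetries is the method of Barrett \cite{Ba82}. The radial derivative in
$z_1$ already plays a central part in \cite{BEP15}, where Gaussians also occur,
as convergence factors in the correction series.

The result contains the theorem of \cite{BEP15} and solves both problems.

\begin{main}
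Let $\beta>\pi/2$. The operator $\bT$ is a bounded linear projection of
$L^2(D_\beta)$ onto $B(D_\beta)$, and it is bounded on $W^s(D_\beta)$ for
every $s\ge0$.

For each $j\in\mathbb{Z}$ there is a bounded linear projection $\bT_j$ of
$L^2(D_\beta)$ onto $B_j(D_\beta)$ such that
\begin{equation*}
\bT_j:W^s(D_\beta)\rightarrow W^s_j(D_\beta)
\end{equation*}
is bounded for every $s\ge0$, with a bound independent of $j$. In particular,
$\bT_j$ maps $W^s_{\mathscr D}(D_\beta)$ boundedly to $W^s_j(D_\beta)$.
\end{main}

\section{Conjugates of the Bergman projection on $D_\beta$}

From now on we omit $D_\beta$ from the names of function spaces. As in
\cite{Ba92}, we use the function
\begin{equation*}
\ell(z)=\operatorname{Log}\big(z_1e^{-i\log|z_2|^2}\big)+i\log|z_2|^2,
\end{equation*}
where $\operatorname{Log}$ is the principal branch. It is a continuous
logarithm of $z_1$ on $D_\beta$, and is therefore holomorphic. The two
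inequalities defining $D_\beta$ give $|\operatorname{Im}\ell|<\beta$. Writing
$z_1^\alpha=e^{\alpha\ell(z)}$, we thus have
\begin{equation}\label{bdd}
|z_1^{i\lambda}|\le e^{\beta|\lambda|},\qquad\lambda\in\mathbb{R}.
\end{equation}
Both $\rho_t$ and $\delta_t(z)=(e^tz_1,z_2)$, $t\in\mathbb{R}$, are
automorphisms of $D_\beta$, and
\begin{equation}\label{inv}
\ell\circ\delta_t=\ell+t,\qquad \ell\circ\rho_t=\ell .
\end{equation}

Let $\bP:L^2\to B$ be the orthogonal projection. For real $\lambda$ put
\begin{equation*}
\bP_\lambda f=z_1^{i\lambda}\,\bP\big(z_1^{-i\lambda}f\big).
\end{equation*}

\begin{lemma}\label{conj}
The operator $\bP_\lambda$ is a projection of $L^2$ onto $B$ of norm at most
$e^{2\beta|\lambda|}$. It is strongly continuous in $\lambda$, and it commutes
with composition by $\delta_t$ and by $\rho_t$.
\end{lemma}

\begin{proof}
By \eqref{bdd}, multiplication by $z_1^{\pm i\lambda}$ preserves $B$ and has
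norm at most $e^{\beta|\lambda|}$ on $L^2$. This gives the first statement.
These multiplications are strongly continuous in $\lambda$ by dominated
convergence, and hence so is $\bP_\lambda$.

Composition by $\delta_t$ or $\rho_t$ is a constant multiple of a unitary
operator which maps $B$ onto $B$, so it commutes with $\bP$. By \eqref{inv} it
multiplies $z_1^{i\lambda}$ and $z_1^{-i\lambda}$ by reciprocal constants, so
it commutes with $\bP_\lambda$.
\end{proof}

\section{Averaging the Bergman projection}

For an integer $k\ge0$ and $f\in L^2$, define
\begin{equation*}
\bA_kf=\frac1{\sqrt\pi}\int_{\mathbb{R}}e^{-(\lambda-ik)^2}\,
\bP_\lambda f\,d\lambda,
\qquad\text{so that}\quad \bT=\bA_0 .
\end{equation*}

\begin{prop}\label{avg}
Each $\bA_k$ maps $L^2$ to $B$ with norm at most $2e^{k^2+\beta^2}$. The
operator $\bT$ is a projection onto $B$ which commutes with composition by
$\delta_t$ and by $\rho_t$.
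\end{prop}

\begin{proof}
By Lemma \ref{conj} the integrand is a continuous $B$-valued function, and
\begin{equation*}
\frac1{\sqrt\pi}\int_{\mathbb{R}}
\big|e^{-(\lambda-ik)^2}\big|\,\|\bP_\lambda\|\,d\lambda
\le\frac{e^{k^2}}{\sqrt\pi}\int_{\mathbb{R}}
e^{-\lambda^2+2\beta|\lambda|}\,d\lambda\le2e^{k^2+\beta^2}.
\end{equation*}
If $f\in B$, then $\bP_\lambda f=f$ for all $\lambda$, so $\bT f=f$. The
commutation is inherited from the operators $\bP_\lambda$.
\end{proof}

\section{Commutation properties}

We first move powers of $z_1$ through $\bT$.

\begin{prop}\label{powers}
If $g$ and $z_1^kg$ both belong to $L^2$, then
$\bT(z_1^kg)=z_1^k\,\bA_kg$.
\end{prop}

\begin{proof}
Fix $w\in D_\beta$. Let $K(\cdot,w)\in B$ be the Bergman kernel, and write
$u=\ell(w)-\ell(z)$. For any $h\in L^2$,
\begin{equation*}
\bP_\lambda h(w)=\int_{D_\beta}h(z)\,\overline{K(z,w)}\,e^{i\lambda u}\,dV(z).
\end{equation*}
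Here $h\overline{K(\cdot,w)}$ is integrable and
$|e^{i\lambda u}|\le e^{2\beta|\lambda|}$. Evaluation at $w$ is continuous on
$B$, so we may insert this formula in the definition of $\bA_k$ and apply
Fubini's theorem. Since
\begin{equation*}
\frac1{\sqrt\pi}\int_{\mathbb{R}}e^{-(\lambda-ik)^2}e^{i\lambda u}\,d\lambda
=e^{-ku-u^2/4}=\frac{z_1^k}{w_1^k}\,e^{-u^2/4},
\end{equation*}
the result is
\begin{equation}\label{kernel}
w_1^k\,\bA_kh(w)=\int_{D_\beta}z_1^kh(z)\,\overline{K(z,w)}\,
e^{-(\ell(w)-\ell(z))^2/4}\,dV(z).
\end{equation}
For $h=g$ the right side is $\bT(z_1^kg)(w)$, by the case $k=0$ of
\eqref{kernel} applied to the function $z_1^kg$.
\end{proof}

Next we move derivatives through $\bT$. The flows $\delta_t$ and $\rho_t$ are
generated by $X$ and $iY$ respectively, where
\begin{equation*}
X=z_1\partial_{z_1}+\overline z_1\partial_{\overline z_1},\qquad
Y=z_2\partial_{z_2}-\overline z_2\partial_{\overline z_2}.
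\end{equation*}

\begin{prop}\label{fields}
Let $Z$ be $X$ or $iY$. If $f$ and the distribution $Zf$ both belong to $L^2$,
then $Z\bT f=\bT Zf$.
\end{prop}

\begin{proof}
Let $\phi_t$ be the flow of $Z$. In the coordinates $\ell=x+iy$,
$z_2=e^{v+i\theta}$, the field $Z$ is $\partial_x$ or $\partial_\theta$, and
$\phi_t$ is translation in that variable. The fundamental theorem of calculus
for weak derivatives therefore gives
\begin{equation*}
f\circ\phi_t-f=\int_0^t(Zf)\circ\phi_\tau\,d\tau
\end{equation*}
in $L^2$. Applying $\bT$ and using Proposition \ref{avg}, we get
\begin{equation*}
(\bT f)\circ\phi_t-\bT f=\int_0^t(\bT Zf)\circ\phi_\tau\,d\tau
\end{equation*}
in $B$. Now evaluate at a point and differentiate at $t=0$.
\end{proof}

\section{Regularity of the projection $\bT$}

\begin{thrm}\label{reg}
For every $s\ge0$, the operator $\bT$ is bounded on $W^s$.
\end{thrm}

\begin{proof}
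Let $m,k,n\ge0$ be integers with $k+n\le m$, and set
\begin{equation*}
X_k=X(X-1)\cdots(X-k+1),\qquad Y_n=Y(Y-1)\cdots(Y-n+1),
\end{equation*}
with $X_0=Y_0=I$. If $r=|z_1|$, then $X=r\partial_r$. Hence
\begin{equation*}
X_k=r^k\partial_r^k=\sum_{p=0}^k\binom kp z_1^p\,\overline z_1^{\,k-p}\,
\partial_{z_1}^p\partial_{\overline z_1}^{k-p},
\end{equation*}
the last equality being the chain rule for the $k$th derivative of
$a\mapsto f(az_1,z_2)$ at $a=1$. Each monomial $z_1^p\overline z_1^{\,k-p}$
has modulus $|z_1|^k$, and the coefficients of $Y_n$ are polynomials in the
bounded variables $z_2,\overline z_2$. It follows that
\begin{equation*}
\Lambda_{k,n}=z_1^{-k}X_kY_n
\end{equation*}
is a differential operator of order $k+n$ with bounded coefficients on
$D_\beta$. In particular, $\Lambda_{k,n}:W^m\to L^2$ is bounded.

We claim that
\begin{equation}\label{key}
\partial_{z_1}^k\partial_{z_2}^n\bT f=z_2^{-n}\,\bA_k\Lambda_{k,n}f,
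\qquad f\in W^m .
\end{equation}
Suppose first that $f$ vanishes for large $|z_1|$. Then $X^aY^bf\in L^2$
whenever $a+b\le m$. On holomorphic functions $X_kY_n$ acts as
$z_1^kz_2^n\partial_{z_1}^k\partial_{z_2}^n$. Using Proposition \ref{fields}
repeatedly, and then Proposition \ref{powers}, we find
\begin{equation*}
z_1^kz_2^n\,\partial_{z_1}^k\partial_{z_2}^n\bT f
=X_kY_n\bT f
=\bT\big(z_1^k\Lambda_{k,n}f\big)
=z_1^k\,\bA_k\Lambda_{k,n}f,
\end{equation*}
which is \eqref{key}. For general $f\in W^m$, choose
$\chi\in C_0^\infty(\mathbb{C})$ equal to $1$ near $0$. By the Leibniz rule,
$f_N=\chi(z_1/N)f$ tends to $f$ in $W^m$. Thus $\bT f_N\to\bT f$ and
$\bA_k\Lambda_{k,n}f_N\to\bA_k\Lambda_{k,n}f$ in $B$, hence locally uniformly
with all derivatives. So \eqref{key} holds for $f$.

The function $z_2^{-n}$ is bounded on $D_\beta$, and $\bA_k$ is bounded on
$L^2$. By \eqref{key}, every holomorphic derivative of $\bT f$ of order at
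most $m$ has $L^2$ norm at most $C_{m,\beta}\|f\|_{W^m}$. The other
derivatives of $\bT f$ vanish. This proves the theorem for integer $s$.

Finally, an operator with norms $M_0$ and $M_1$ on $W^m$ and $W^{m+1}$ has
norm at most $M_0^{1-\vartheta}M_1^\vartheta$ on $[W^m,W^{m+1}]_\vartheta$
\cite[Theorem 4.1.2]{BL76}. This covers the remaining values of $s$.
\end{proof}

\section{The projections $\bT_j$}

The orthogonal projection of $L^2$ onto $L^2_j$ is
\begin{equation*}
Q_jf=\frac1{2\pi}\int_0^{2\pi}e^{-ij\theta}\,f\circ\rho_\theta\,d\theta .
\end{equation*}
Define $\bT_j=\bT Q_j$.

\begin{thrm}\label{modes}
The operator $\bT_j$ is a bounded projection of $L^2$ onto $B_j$. For every
$s\ge0$ it maps $W^s$ to $W^s_j$, with norm at most that of $\bT$ on $W^s$.
\end{thrm}

\begin{proof}
Since $\bT$ commutes with rotations, $\bT_j=\bT Q_j=Q_j\bT$. So $\bT_j$ takes
values in $B\cap L^2_j=B_j$ and is the identity there. Composition by
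$\rho_\theta$ is an isometry of each $W^m$. Hence $Q_j$ has norm at most $1$
on $W^m$, and by interpolation on every $W^s$. The bound now follows from
Theorem \ref{reg}.
\end{proof}

Proposition \ref{avg} and Theorems \ref{reg} and \ref{modes} together give the
Main Theorem.

\section{Remarks}

Our operators satisfy $\sum_j\bT_jf=\bT f$ in $L^2$, because $\bT_j=Q_j\bT$.
This is the kind of summation that was obstructed in \cite{BEP15} by bounds
growing exponentially in $j$. We make no claim about the sum of the particular
operators constructed there.

No boundary condition is needed in Theorem \ref{reg} because $\Lambda_{k,n}$
has bounded coefficients. In the product $X(X-1)\cdots(X-k+1)$ all terms of
order less than $k$ cancel. Estimating the powers of $X$ separately would
leave negative powers of $|z_1|$, and would call for a Hardy inequality.

By \eqref{kernel}, the kernel of $\bT$ is that of $\bP$ multiplied by
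$e^{-(\ell(w)-\ell(z))^2/4}$. This factor is holomorphic and equals $1$ on the
diagonal, so the reproducing property survives. It also decays faster than
every power of $|w_1|$ as $w_1\to0$ with $z$ fixed. It therefore suppresses
the non-integer powers of $w_1$ which, by \cite{Ba92}, make $\bP$ irregular.

Lastly, dilation invariance is essential to the argument, which therefore does
not apply to the smoothly bounded worm domains.

\end{document}
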